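\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\vto}{\dashrightarrow}
\DeclareMathOperator{\bs}{BS}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}

\title{Linear mapping tori of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which ascending HNN-extensions of finitely generated free groups are linear: the non-linear groups of Wehrfritz and Dru\c tu--Sapir are the only obstruction. It follows that every such extension without a subgroup $\bs(1,n)$, $n\geqslant2$, is linear, and so is every finitely generated virtually free-by-cyclic group.
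\end{abstract}

\maketitle

\section{Introduction}

By a \emph{mapping torus} we mean a group
\[
G=\langle F,t\mid txt^{-1}=\phi(x),\ x\in F\rangle,
\]
where $\phi$ is an injective endomorphism of a finitely generated free group $F$. Its \emph{height} is the homomorphism $h\colon G\to\Z$ that kills $F$ and sends $t$ to $1$. Mapping tori are coherent by Feighn--Handel \cite{FH} and residually finite by Borisov--Sapir \cite{BS}. They need not be linear. Wehrfritz \cite{Weh} showed that the groups
\[
W_{k,l}=\langle a,b,t\mid tat^{-1}=a^k,\ tbt^{-1}=b^l\rangle,\qquad k,l\geqslant2,
\]
are not linear over any field, and Dru\c tu--Sapir \cite{DS} used them to exhibit a residually finite one-relator group that is not linear. Our main result says that nothing else can go wrong.

\begin{theorem}\label{main}
For a mapping torus $G$ as above, the following are equivalent:
\begin{enumerate}[(a)]
\item\label{a} $G$ embeds in $\GL_n(\CC)$ for some $n$,
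\item\label{b} $G$ is linear over some field,
\item\label{c} $G$ contains no $W_{k,l}$ with $k,l\geqslant2$.
\end{enumerate}
\end{theorem}

Concretely, \ref{c} says that no power of $\phi$, composed with an inner automorphism, raises two non-commuting elements to proper powers of themselves. The choice of $\CC$ in \ref{a} matters. The group $\bs(1,2)$ is not linear over $\Z$, and Button \cite{But} showed that Gersten's free-by-cyclic group is not linear in positive characteristic.

\subsection{Applications}

Most earlier linearity results for mapping tori come from special cube complexes. Hagen--Wise cubulated hyperbolic mapping tori when $\phi$ is an automorphism \cite{HW15} or is irreducible \cite{HW16}, and these groups are then linear by Agol \cite{Agol} and Haglund--Wise \cite{HaW}. Gersten's group is not virtually special. Its linearity was proved only recently by Wise, who treated all residually finite tubular groups \cite{WiseT} and graph manifold groups \cite{WiseG}; see also Wu--Ye \cite{WY}.

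Mutanguha \cite{Mut} asked whether hyperbolic mapping tori are virtually free-by-cyclic, and Kielak--Linton \cite{KL} showed that the virtually compact special ones are. For linearity we need neither hyperbolicity nor specialness.

\begin{corollary}\label{noBS}
A mapping torus that contains no $\bs(1,n)$ with $n\geqslant2$ is linear.
\end{corollary}

This applies whenever $\phi$ is an automorphism. Linton \cite{Lin} embedded each finitely generated free-by-cyclic group, with free kernel of any rank, in one whose kernel has finite rank. Inducing representations, we obtain the following.

\begin{corollary}
Finitely generated virtually free-by-cyclic groups are linear.
\end{corollary}

Kielak--Linton \cite{KL} characterised virtually free-by-cyclic groups homologically among hyperbolic virtually compact special groups. Fisher \cite{Fis} extended this to virtually RFRS groups, whose definition does not involve linearity.

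\begin{corollary}
A finitely generated virtually RFRS group $G$ with $\cd_\Q(G)\leqslant2$ and $b_2^{(2)}(G)=0$ is linear.
\end{corollary}

\subsection{Overview}

We induct on the rank of $F$, following the scheme of Dahmani--Krishna--Mutanguha \cite{DKM}. A mapping torus is assembled from three-manifold groups and products along tori, or splits over $\Z$ into smaller mapping tori, or is hyperbolic relative to smaller mapping tori. In each case we first extend representations of the parts to a finite-index subgroup of the whole, and then deform the extension until it is faithful.

Sections \ref{s:defects} and \ref{s:rel} deal with relatively hyperbolic groups. We show that the obstruction to extending a representation can be absorbed by commutators placed along quasi-convex walls of a Dehn filling. Section \ref{s:flex} formulates the inductive hypothesis.

Sections \ref{s:trees} and \ref{s:comb} deal with actions on trees. The usual way to make a representation of a graph of groups faithful is Shalen's leading-coefficient method \cite{Sha}; see also \cite{DT,WiseT}. It gives hyperbolic elements transcendental eigenvalues, whereas later stages of our induction need some of them to be unipotent. We replace it with a deformation that preserves their eigenvalues. Baumslag--Solitar subgroups cause a further difficulty, which we overcome using eigenvectors in place of fixed vectors. The idea of matching unipotent blocks slope by slope is due to Wise \cite{WiseT}.

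In Section \ref{s:final} we complete the induction and obtain the following stronger statement.

\begin{theorem}\label{strong}
Let $G$ be a mapping torus containing no $W_{k,l}$. Let $c_1,\dots,c_m\in G$ have non-zero height, and suppose that no non-trivial power of any $c_i$ lies in a subgroup $\bs(1,n)$ with $n\geqslant2$. Then $G$ has a faithful finite-dimensional complex representation in which all eigenvalues of each $c_i$ are roots of unity.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly \ref{a} implies \ref{b}, and \ref{b} implies \ref{c} by Wehrfritz's theorem. Theorem \ref{strong} with $m=0$ shows that \ref{c} implies \ref{a}.
\end{proof}

\section{Absorbing defects}\label{s:defects}

In this section $\Gamma$ is a hyperbolic, virtually compact special group acting freely and cocompactly on a simply connected $2$-complex $Y$. Quasi-convex subgroups of $\Gamma$ are separable and are virtually retracts of finite-index subgroups \cite{HaW}. A product of two of them is separable \cite{Min}. We write $\Lambda A\subset\partial\Gamma$ for the limit set of $A$.

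A \emph{wall} $(R,S)$ consists of a set $R$ of vertices and a quasi-convex subgroup $S$ that preserves $R$ and has finitely many orbits in the set $\delta R$ of edges joining $R$ to its complement $R^c$.

\begin{lemma}\label{wall}
Let $A$ and $B$ be disjoint sets of vertices with disjoint limit sets. There is a wall $(R,S)$ with $A\subset R$ and $B\subset R^c$, such that $\Lambda A$ misses $\Lambda R^c$, $\Lambda B$ misses $\Lambda R$, and both miss $\Lambda S$.
\end{lemma}

\begin{proof}
We may assume that $A$ and $B$ are infinite. Call a wall \emph{small} if $\Lambda R$ misses $\Lambda B$. In a cubulation of $\Gamma$, a ray to a point of $\Lambda A$ crosses infinitely many hyperplanes. Only finitely many of them accumulate at that point, and the half-spaces beyond them shrink to it. Hence there are finitely many small walls $R_i$ such that the open sets $\partial\Gamma-\Lambda R_i^c$ cover $\Lambda A$.

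We claim that the union of two small walls $R_1,R_2$ lies in a small wall. Adding both to the wall structure gives a cubulation \cite{Sag} in which $R_i$ is the preimage of a half-space $V_i$. Let $H_i$ be its hyperplane, $S_i$ its stabiliser, and $o$ a vertex outside $V_1\cup V_2$. By separability, there are finite-index subgroups $S_i'\leqslant S_i$ containing $S_1\cap S_2$ whose other elements are as long as we please. Put $Q=\langle S_1',S_2'\rangle$.

We argue as in Gitik's combination theorem \cite{Git}. For $q\in Q$, a point of a hyperplane $qH_i\neq H_1,H_2$ lies near some $s_1\cdots s_ks\,o$. Here $k\geqslant1$, the factors come alternately from $S_1$ and $S_2$, and $s_j\in(S_1'\cup S_2')-(S_1\cap S_2)$. Move elements of $S_1\cap S_2$ between adjacent factors so as to minimise the total length. The Gromov products at the corners are then bounded in terms of $S_1$ and $S_2$ alone, so the broken geodesic is a uniform quasi-geodesic. Thus $Q$ is quasi-convex, and these hyperplanes are far from $o$ and visually close to $\Lambda H_1\cup\Lambda H_2$.

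Let $R$ be the union of the half-spaces that miss $o$ and are bounded by some $qH_i$. Then $\Lambda R$ misses $\Lambda B$. The group $Q$ acts cocompactly on a convex subcomplex $Z$ containing $o$ and the carriers of the $qH_i$. The stabiliser $S$ of $R$ in $Q$ acts cocompactly on the convex set $Z-R$. So $S$ is quasi-convex and has finitely many orbits in $\delta R$, proving the claim.

We now have a wall with the required limit sets. The set $D=(A-R)\cup(B\cap R)$ is finite. Since $\Lambda S\subset\Lambda R\cap\Lambda R^c$, only finitely many $S$-translates of $D$ meet $A\cup B$. Pass to a finite-index subgroup of $S$ for which only $D$ itself does, and correct $R$ on $SD$.
\end{proof}

Let $L$ be a group. An \emph{$L$-cochain} $\omega$ labels oriented edges by elements of $L$, with opposite edges receiving inverse labels. The \emph{holonomy} of a path is the product of its labels. A \emph{defect} is a $2$-cell whose boundary has non-trivial holonomy. A function $\psi$ from vertices to $L$ defines a \emph{gauge change}, replacing $\omega(xy)$ by $\psi(x)\omega(xy)\psi(y)^{-1}$.

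\begin{theorem}\label{absorb}
Let $\omega$ be an $[L,L]$-cochain with finitely many defects. Suppose either that $\dim\partial\Gamma\leqslant1$, or that $\omega$ is the image under a homomorphism $\Z\to[L,L]$ of a $\Z$-cochain with finitely many defects. Let $E$ be a subcomplex on which a quasi-convex subgroup $S_0$ acts cocompactly, and suppose that $\omega=1$ on $E$ and near $\Lambda S_0$. Let $B$ be a finite subcomplex.

Then there are a finite-index subgroup $\Gamma'\leqslant\Gamma$ and a $\Gamma'$-invariant $L$-cochain that agrees with $\omega$ on $B\cup E$ and whose defects are $\Gamma'$-translates of defects of $\omega$.
\end{theorem}

\begin{proof}
\emph{Step 1: moving $\omega$ onto disjoint walls.}
Each neighbourhood of a boundary point contains a smaller one whose vertices are joined, and whose loops are filled, inside the first. So near each boundary point we can write $\omega(xy)=\varphi(x)^{-1}\varphi(y)$, and the germ of $\varphi$ is unique up to left multiplication by a constant. These germs form a principal bundle over $\partial\Gamma$ with discrete structure group, trivialised near $\Lambda S_0$ by $\varphi=1$.

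The bundle and this trivialisation are pulled back from a finite graph, by a map sending a neighbourhood of $\Lambda S_0$ to a vertex. In the first case the graph is the nerve of a cover of multiplicity two, and in the second it is a circle. Take the preimages of neighbourhoods of the vertices and of the middle parts of the edges. We obtain compact sets $K^\pm$ whose interiors cover $\partial\Gamma$, and functions $\varphi^\pm$ as above defined near $K^\pm$, with $K^-\cap\Lambda S_0=\emptyset$ and $\varphi^+=1$ near $\Lambda S_0$.

Near $K^+\cap K^-$, the function $\varphi^-(\varphi^+)^{-1}$ is locally constant and takes finitely many values in $[L,L]$. We may write it as $a_r\cdots a_1$, where
\[
a_k=b_k^{\chi_k}c_kb_k^{-\chi_k},\qquad b_k,c_k\in L,
\]
and $\chi_k$ is locally constant with values in $\{0,1\}$. Indeed, $c\cdot b^{\chi}c^{-1}b^{-\chi}$ is a prescribed commutator where $\chi=1$, and is trivial elsewhere.

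Apply Lemma \ref{wall} to level sets of a continuous function separating the complements of the interiors of $K^+$ and $K^-$. This gives walls $(R_k,S_k)$, $1\leqslant k\leqslant r$, whose limit sets $\Lambda S_k$ are disjoint and lie in the interior of $K^+\cap K^-$. Outside a finite set, we have $R_1\supset\dots\supset R_r$, the function $\varphi^-$ is defined on $R_1$, and $\varphi^+$ is defined on $R_r^c$. Change gauge by $1$ on a large finite set, and elsewhere by
\[
\varphi^+\text{ on }R_1^c,\qquad a_k\cdots a_1\varphi^+\text{ on }R_k-R_{k+1},\qquad \varphi^-\text{ on }R_r.
\]
This does not alter $\omega$ on $B\cup E$. Now, with finitely many exceptions, $\omega$ equals $a_k$ on edges leaving $R_k$ and is trivial off $\bigcup\delta R_k$.

\emph{Step 2: closing up the walls.}
For $0\leqslant k\leqslant r$, choose a connected $S_k$-cocompact subcomplex $N_k$. Let $N_0$ contain $E$, and for $k\geqslant1$ let $N_k$ contain $\delta R_k$ and all cells adjacent to it. Extend $\chi_k$ to all vertices of $N_k$. Its coboundary $\delta\chi_k$ has finite support, and we count these edges among the exceptions. Enlarge $B$ so that it is connected, meets each $N_k$ in a non-empty connected set, and contains the sets $N_j\cap N_k$ for $j\neq k$, the exceptional edges and the cells adjacent to them.

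Replace each $S_k$ by a deep finite-index subgroup. By the broken geodesic argument above, they generate a quasi-convex free product $Q=S_0*\dots*S_r$, and $N=Q(B\cup\bigcup N_k)$ is a tree of spaces. That is, the translates of $B$ are disjoint, $N_k$ meets only those in $S_kB$, and distinct translates of the $N_k$ meet only inside $QB$. Choose a finite-index subgroup $\Gamma'$ that retracts onto $Q$ and satisfies $\gamma N\cap N=\emptyset$ for $\gamma\in\Gamma'-Q$.

On $N_k$, the sum of the $S_k$-translates of $\delta\chi_k$ is the coboundary of an integer-valued function $n_k$ that equals $\chi_k$ on $B\cap N_k$. We have $n_k(sx)=n_k(x)+\nu_k(s)$ for a homomorphism $\nu_k\colon S_k\to\Z$. Define $\mu\colon\Gamma'\to Q\to L$ by killing $S_0$ and sending $s\in S_k$ to $b_k^{\nu_k(s)}$.

Define a cochain $\omega_1$ as follows. It equals $\omega$ on $B$. On an edge outside $S_kB$ that leaves $R_k$ at $x$, it equals $b_k^{n_k(x)}c_kb_k^{-n_k(x)}$. It is extended by the rule $\omega_1(\gamma e)=\mu(\gamma)\omega_1(e)\mu(\gamma)^{-1}$, and is trivial on all remaining edges. A cell outside $\Gamma'B$ meets at most one translate of one $\delta R_k$, and $n_k$ is constant on it. So it is not a defect.

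Finally, choose a $\mu$-equivariant function from vertices to $L$ that is trivial on $B\cup N_0$. Changing gauge by its inverse makes $\omega_1$ invariant.
\end{proof}

\section{Relatively hyperbolic groups}\label{s:rel}

A \emph{virtual homomorphism} $G\vto L$ is a homomorphism defined on a finite-index subgroup, which we are always free to shrink. It \emph{kills} a subgroup if it is virtually trivial on it. A \emph{virtual class} is a virtual homomorphism to $\Q$. All representations are complex and finite-dimensional.

\begin{definition}
Let $\chi$ be a character of $C\leqslant G$. A \emph{probe} for $(C,\chi)$ is a representation $\theta$ of a finite-index subgroup $G'$, with a covector $\xi$ and a vector $\eta$, such that
\[
\xi(\eta)=0,\qquad \xi\,\theta(c)=\chi(c)\,\xi,\qquad\theta(c)\eta=\eta\qquad(c\in C\cap G').
\]
It \emph{sees} a subset of $G$ if $\xi(\theta(g)\eta)\neq0$ for all $g\in G'$ in that subset. It \emph{detects} $C$ if it sees $G-C$.
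\end{definition}

Our groups are countable. So, given finitely many probes for $(C,\chi)$, their direct sum with generically rescaled covectors sees everything that one of them sees.

Let $G$ be finitely generated and hyperbolic relative to infinite subgroups $P_1,\dots,P_r$. A \emph{filling} is the quotient by the normal closure of subgroups $N_i\lhd P_i$. It is \emph{long} if the $N_i$ avoid a large finite set of non-trivial elements. We call $G$ \emph{specially filled} if it has arbitrarily long fillings that are hyperbolic and virtually compact special, with the $N_i$ of finite index in any prescribed finite-index subgroups of the $P_i$. We call it \emph{two-dimensional} if, in addition, the boundaries of these fillings have dimension at most one.

Wise's malnormal special quotient theorem \cite{WiseB}, in the relatively hyperbolic form of Einstein \cite[Theorem 2]{Ein}, implies that $G$ is specially filled whenever it is virtually compact special.

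\begin{lemma}\label{twodim}
Suppose that $G$ has arbitrarily long fillings $\hat G$, with kernels inside any prescribed finite-index subgroups of the $P_i$, with the following properties. The $P_i$ have virtually cyclic images, $\hat G$ is virtually compact special, and $\hat G$ is virtually the fundamental group of a finite aspherical $2$-complex. Then $G$ is specially filled and two-dimensional.
\end{lemma}

\begin{proof}
Fill $\hat G$ further along deep cyclic subgroups, using Wise's theorem. The kernel is free on one conjugate of a generator from each of its own conjugacy classes of such conjugates \cite{DGO}. Attaching discs along these classes to the corresponding cover of the $2$-complex therefore gives a contractible $2$-complex. So the filling has virtual cohomological dimension at most two, and we conclude by \cite{BM}.
\end{proof}

Call $\rho\colon P_i\vto L$ \emph{extensible} if it takes values in $[L,L]$, and either $G$ is two-dimensional or $\rho$ factors through $\Z$.

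\begin{theorem}\label{rel}
Let $G$ be specially filled.
\begin{enumerate}
\item An extensible $\rho\colon P_1\vto L$ extends to a homomorphism $G'\to L$, with $G'$ of finite index, that is trivial on all peripheral subgroups of $G'$ other than the $G'$-conjugates of $P_1\cap G'$.
\item For each $i$, let $\rho_i$ be a faithful virtual representation of $P_i$ that is a direct sum of extensible maps to special linear groups. Let $\chi$ be a character of $C\leqslant P_1$ that is trivial or is a quotient of $\rho_1|_C$. Then some probe for $(C,\chi)$ sees $G-P_1$. Its restriction to each peripheral subgroup is a direct sum of trivial representations and conjugates of the given summands.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be the cusped graph of Groves--Manning \cite{GM}, and let $\delta$ be a hyperbolicity constant for $X$ and for all its long fillings \cite{AGM}. Fix integers $D\gg m\gg\kappa\gg\delta$. Choose a filling $\Gamma=G/K$ as in the definition, with the given maps defined on the $N_i$. Take it so long that $X\to\bar X=K\backslash X$ is an isometric embedding on balls of radius $100D$ centred at depth zero. We may also assume that $K$ is a free product of conjugates of the $N_i$, one for each horoball of $\bar X$ \cite{DGO}.

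Let $Y$ be the part of $\bar X$ of depth at most $D$, with the following $2$-cells. We attach the usual cells of the horoballs, the relators of a finite relative presentation, and \emph{filling cells} that make the depth-$D$ level of each horoball simply connected. Then $Y$ is as in Section \ref{s:defects}. We may assume that all cells other than the filling cells have length at most $\delta$.

(1) Let $v$ be a horoball of $\bar X$. Kill the free factors of $K$ other than that of $v$, and apply $\rho$ to the remaining one. This gives a cochain $\omega_v$ on $\bar X$. Its holonomy is trivial on loops that lift to $X$ and on loops in other horoballs, so its defects are filling cells of $v$.

Apply Theorem \ref{absorb} to the horoball of $P_1$, with $B=v\cap Y$ and $\Gamma'$ torsion-free. Let $G'$ be the preimage of $\Gamma'$. The lift of the resulting cochain to $X$ is $G'$-invariant and has trivial holonomy on all loops. It defines the required homomorphism.

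(2) Add a trivial summand to each $\rho_i$, and replace it by the sum of its finitely many $P_i$-conjugates. Define $\omega_v$ using these representations.

\emph{Step 1: walls.}
A \emph{segment} is a geodesic $\sigma=[p,q]$ in $\bar X$ of length $2m+1$ and depth at most $7D/8$. There are finitely many orbits of segments. Put $\beta(y)=d(y,p)-d(y,q)$. By hyperbolicity, $\beta$ varies by at most $\kappa$ near each point of $\partial\Gamma$ and on each cell. For filling cells this holds because the part of a horoball below depth $D$ is convex and far from $\sigma$.

By Lemma \ref{wall}, we may choose equivariantly a wall $R_\sigma$ that separates $\{\beta\geqslant2\kappa\}$ and the second half of $\sigma$ from $\{\beta\leqslant-2\kappa\}$ and the first half. Its \emph{carrier}, the union of $\delta R_\sigma$ and the adjacent cells, lies in $\{|\beta|\leqslant4\kappa\}$. So does a neighbourhood of the limit set of its stabiliser. In particular, disjoint segments on a common geodesic have disjoint carriers.

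Suppose that $\sigma$ descends vertically in a horoball $v$. Geodesics from $p$ to the set $\{\beta\leqslant4\kappa\}$ do not enter $v$ below the depth of $q$. Coning to $p$ therefore divides any loop in this set into short loops of trivial $\omega_v$-holonomy. After a gauge change, Theorem \ref{absorb} applies to each summand, with $E$ the carrier. We obtain a virtually invariant cochain $\omega_\sigma$ that is trivial on the carrier and agrees up to gauge with $\omega_v$ on $v\cap Y$.

\emph{Step 2: paths.}
Let $o\in X$ have depth $D$ in the horoball of $P_1$, and let $g\notin P_1$. Take a geodesic from $o$ to $go$ that has the standard form in each horoball: it descends vertically, moves horizontally, and ascends vertically \cite{GM}. Replace the parts below depth $D$ by paths at depth $D$. We select segments on the image of this path in $Y$.

Select a vertical segment around depth $D/4$ on the initial ascent, and another on the final descent. Now consider an excursion that went below depth $D$. If the images of its two vertical rays are at distance more than one at depth $D/2$, select a segment around depth $D/4$ on each. These lie on a common geodesic of $\bar X$. Otherwise, insert at most one horizontal edge at depth $D/2$ so that the two rays have the same image below it. Select a segment around depth $3D/4$, which is then traversed twice. The two rays are distinct in $X$, so the loop between these traversals has non-trivial $\omega_v$-holonomy.

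On the rest of the path, select disjoint segments with gaps of length at most $10D$. By the choice of filling, a stretch containing three consecutive ones is geodesic in $\bar X$, up to the inserted edges. Thus the selected segments $\sigma_1,\dots,\sigma_s$ satisfy:
\begin{enumerate}[(i)]
\item between $\sigma_{j-1}$ and $\sigma_{j+1}$, or the relevant end of the path, the path crosses $\delta R_{\sigma_j}$ exactly once;
\item either $\sigma_j$ and $\sigma_{j+1}$ have disjoint carriers, or they are two traversals of one vertical segment $\sigma$ and the loop between them has non-trivial $\omega_\sigma$-holonomy.
\end{enumerate}
The stretches in (i) have uniformly bounded diameter in $Y$. By separability of quasi-convex subgroups and their products, there is a torsion-free finite-index subgroup $\Gamma'\lhd\Gamma$, independent of $g$, such that (i) and (ii) still hold when each wall is replaced by its $\Gamma'$-orbit. We also require that $\Gamma'$ preserves every $\omega_\sigma$, and that distinct walls in one $\Gamma'$-orbit have disjoint carriers. Let $G'$ be the preimage of $\Gamma'$.

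\emph{Step 3: the representation.}
We adapt the transvection representations of right-angled Artin groups. A \emph{label} $H$ is a $\Gamma'$-orbit of segments. It has an orbit of walls and a cochain $\omega_H$, with values in a countable group $L_H\leqslant\GL(V_H)$. For non-vertical segments we take $\omega_H$ trivial. Distinct labels are \emph{adjacent} if their carriers meet.

Choose a functional $\ell_H$ on $\End(V_H)$ with $\ell_H(x)\neq\ell_H(1)$ for $x\in L_H-\{1\}$. In an auxiliary space $W_0$, choose vectors $b_H,\eta$ and covectors $b_H^*$ with $b_H^*(\eta)=1$ and $b_H^*(b_H)=-\ell_H(1)$. For $H\neq H'$, let $b_H^*(b_{H'})$ be $0$ if the labels are adjacent and $1$ otherwise. Let $\prod L_H$ act on $W_0\oplus\bigoplus\End(V_H)$ by left multiplication, and put
\[
s_H=1+u_H\,(1_{V_H}+b_H)\otimes(\ell_H+b_H^*),
\]
where the $u_H$ are algebraically independent over all other entries.

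Label each edge by the product over $H$ of $s_H^{\pm1}$ if it crosses a wall labelled $H$, and of $\omega_H$ otherwise. On any cell the contributions of different labels commute, and the letters $s_H$ cancel. As in (1), we obtain a representation $\theta$ of $G'$. Peripheral subgroups act through the $\omega_H$, as required.

Call $H$ \emph{initial} if it contains a vertical segment in the horoball of $P_1$. For such $H$, choose a $\chi$-eigencovector for $C\cap G'$ on $\End(V_H)$ that vanishes nowhere on $L_H$. Let $\xi$ be the sum of these.

Along the path of Step 2, $\theta(g)$ is a word in the conjugates $s_{H,x}=xs_Hx^{-1}$, $x\in L_H$, followed by an element fixing $\eta$. Regard this word as an element of the right-angled Artin group in which generators with adjacent labels commute. The covector of one generator pairs non-trivially with the vector of another exactly when they do not commute.

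By (ii), the letters at consecutive selected segments do not commute. By (i), the first cancellation involving a selected letter would have to pass a neighbouring selected letter. So none of them cancels, and the reduced word contains a syllable with an initial label.

Order the syllables of the reduced word by the transitive closure of the relation `precedes and does not commute with'. Syllables with the same label are comparable. Let $\Pi$ consist of those that are at or above a syllable with an initial label. Expanding $\xi(\theta(g)\eta)$ gives a sum over chains in $\Pi$. Order the labels, and form a chain greedily: take all syllables with the first label, then all with the second label that are comparable with those already taken, and so on. This is the only chain with the lexicographically largest monomial in the $u_H$. It is a maximal chain, so it starts with an initial label and its consecutive terms do not commute. Its coefficient is therefore non-zero.
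\end{proof}

\section{Flexible mapping tori}\label{s:flex}

From now on, $G$ is a mapping torus containing no $W_{k,l}$. Its finite-index subgroups are again such mapping tori. The group $\ker h$ is locally free.

Let $h(c)>0$. We call $c$, and $\langle c\rangle$, \emph{singular} if a positive power of $c$ commutes with a non-trivial element of $\ker h$. We call them \emph{dilating} if a positive power of $c$ conjugates such an element to a proper power of itself.

\begin{lemma}\label{dilate}
A dilating element is not singular. It normalises a unique maximal locally cyclic subgroup $U\leqslant\ker h$, whose normaliser is $U\rtimes\Z\cong\bs(1,n)$ with $|n|\geqslant2$.
\end{lemma}

\begin{proof}
An element of positive height conjugates $t^{-k}Ft^k$ into itself for large $k$. So if it normalises a maximal locally cyclic subgroup $U$, it acts on $U$ by an integer. This describes the normaliser. If a power of $c$ dilated two such subgroups, then non-trivial elements of them would generate a free group, and together with a power of $c$ a group $W_{k,l}$. So $U$ is unique, and is normalised by everything that commutes with a power of $c$. Since $U$ is self-normalising in $\ker h$, the element $c$ is not singular.
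\end{proof}

We call these normalisers \emph{dilation subgroups}. A subgroup is \emph{isolated} if it is a dilation subgroup, or if it is maximal cyclic, of non-zero height, and neither singular nor dilating. Isolated subgroups are maximal metabelian, hence separable, and are their own commensurators.

A \emph{marking} of $G$ is a finite set of conjugacy classes of subgroups, called \emph{members}. Each member is isolated, singular cyclic, or isomorphic to $\Z^2$. We do not distinguish between commensurable members. All dilation members, and any chosen classes of isolated cyclic members, are declared \emph{loose}.

A virtual representation is \emph{admissible} if it is virtually unipotent on every member that is not loose. Admissibility is preserved by sums, tensor products, duals, complex conjugation, conjugation in $G$, and induction. A \emph{weight} for a member $C$ is a character $\lambda^h$ with $\lambda>0$, where $\lambda=1$ unless $C$ is loose and cyclic. A \emph{target} is one of the groups $\SL_n(\CC)$ or the infinite dihedral group $D_\infty$.

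Consider the following properties of a marked group.
\begin{itemize}
\item[(E)] If $C$ is an isolated member and $L$ is a target, then every $\rho\colon C\vto L$ extends to some $G\vto L$ that kills the members not conjugate to $C$. Its restriction to each conjugate of $C$ is trivial or is a conjugate of $\rho$.
\item[(D)] For each member $C$ and each weight $\chi$ for it, some admissible probe for $(C,\chi)$ detects $C$.
\end{itemize}

A subgroup is \emph{fully separable} if all its finite-index subgroups are separable in $G$.

\begin{definition}
The group $G$ is \emph{flexible} if its dilation subgroups are fully separable, and every finite-index subgroup satisfies (E) and (D) for every marking.
\end{definition}

Properties (E) and (D) pass from a finite-index subgroup to the whole group. So flexibility is insensitive to finite index, and in proving (E) or (D) we may pass to finite-index subgroups at will. The groups $\Z$ and $\bs(1,n)$, $|n|\geqslant2$, are trivially flexible. So is $\Z^2$, where a cyclic subgroup is detected by a homomorphism to $\Q$ that kills it.

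\begin{lemma}\label{tools}
Let $G$ be flexible and marked.
\begin{enumerate}
\item For each isolated member $C$, some virtual class $\alpha$ equals $h$ on $C$ and kills the members not conjugate to $C$. If $C$ is loose, the characters $\lambda^\alpha$ are admissible. This uses only \textup{(E)}.
\item $G$ has a faithful admissible representation.
\item Let $C$ be a member and $C'$ an isolated member, with weights $\chi,\chi'$ that are not both non-trivial if $C$ and $C'$ are conjugate. Some admissible representation $\theta$ of $G$ has a virtual $\chi$-eigencovector $\xi$ for $C$ and a virtual $\chi'$-eigenvector $\eta$ for $C'$, such that $\xi(\theta(g)\eta)=0$ exactly when $gC'g^{-1}=C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply (E) to $h\colon C\to\Z\leqslant D_\infty$. For (2), enlarge the marking so that it has a cyclic or dilation member $C$. The kernel of a probe detecting $C$ lies in $C$. Add a representation that is faithful on $C$, using $h$ or (E), and induce.

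For (3), we may work on one coset of a normal finite-index subgroup $G'$ at a time, and then induce and add. Choose $G'$ using (D). If the coset contains an element conjugating $C'$ to $C$, use a translate of the probe from (D) or of its dual. Otherwise, $C$ and $gC'g^{-1}$ are not conjugate in $G'$ for $g$ in the coset. Apply (1) in $G'$ and use products of characters $\lambda^\alpha$ on the cosets of a smaller subgroup.
\end{proof}

\begin{proposition}\label{relstep}
Suppose that $G$ is hyperbolic relative to flexible mapping tori whose heights are restrictions of $h$. Suppose that it is specially filled and two-dimensional, and remains so when finitely many maximal loxodromic cyclic subgroups are made peripheral. Then $G$ is flexible.
\end{proposition}

\begin{proof}
The hypotheses pass to finite-index subgroups, and the fillings show that $G$ induces the full profinite topology on its peripheral subgroups. Given a marking, make its loxodromic members peripheral. Every member is now parabolic, and (E) follows from Theorem \ref{rel}(1).

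For (D), let $C\leqslant P_1$. By Theorem \ref{rel}(1), a probe detecting $C$ in $P_1$ extends to $G$. Here and below, we add an inverse determinant as a summand in order to land in a special linear group. Theorem \ref{rel}(2) gives a probe that sees $G-P_1$. Its inputs are the representations of Lemma \ref{tools}(2), together with $\lambda^\alpha$ if the weight is non-trivial.
\end{proof}

\section{Actions on trees}\label{s:trees}

In this section the marked group $G$ acts cocompactly and without inversions on a tree $T$, with fully separable vertex and edge stabilisers. We assume that each member is elliptic, or is isolated cyclic and hyperbolic. The axes of the hyperbolic members are the \emph{marked axes}. After passing to a finite-index subgroup, we may assume that they immerse in $G\backslash T$.

\subsection{Extending representations}

Fix a target $L$. A \emph{piece} at a vertex $v$ is a virtual homomorphism $G_v\vto L$, up to restriction and conjugation in $L$. Its \emph{type} on an edge $e$ at $v$ is its restriction to $G_e$, up to the same equivalence. A \emph{system} is a $G$-invariant assignment of non-negative rational masses to non-trivial pieces, with finite support at each vertex.

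A system is \emph{balanced} if each non-trivial type on each edge receives the same mass from both endpoints. It is \emph{mortal} if the following holds for each edge $e$ of an oriented marked axis and each non-trivial type of positive mass on $e$. There are pieces of positive mass at the next few vertices, such that the first has the given type on $e$, consecutive ones have the same type on the edge between them, and the last kills the next edge.

\begin{proposition}\label{extend}
Every piece of positive mass in a balanced mortal system extends to some $G\vto L$ that kills the hyperbolic members. Its restriction to each vertex stabiliser is trivial or has positive mass.
\end{proposition}

\begin{proof}
Choose a finite-index subgroup $G_0\lhd G$ on whose vertex stabilisers the pieces are defined, and on whose edge stabilisers equal types are conjugate. By M.~Hall's theorem, there is a finite cover $\Theta$ of $G_0\backslash T$ in which the marked axes project to embedded cycles. Let $\Theta_p$ be its mod $p$ homology cover. The number of marked cycles in $\Theta_p$ is polynomial in $p$, and each is embedded of length at least $p$.

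Scale the masses to be integers, and place that many copies of each piece over each vertex of $\Theta_p$. Over each edge, match the copies having a given non-trivial type at its two ends, independently and uniformly at random. This produces a graph immersed in $\Theta_p$. By mortality, a given copy can be followed for $k$ steps along a marked cycle of length at least $k$ with probability $O(q^k)$, where $q<1$ does not depend on $p$. So for large $p$, some outcome contains no lift of a complete marked cycle.

Let $\Delta$ be a component of this graph containing a translate of the given piece. It determines a subgroup $Q\leqslant G_0$. The pieces glue to a homomorphism $Q\to L$ that is trivial on the groups of all edges leaving $\Delta$. Embed $\Delta$ in a finite cover of $\Theta_p$, with corresponding subgroup $G'$. Let $P$ be the image of $Q$ in $L\times\pi_1\Delta$, a finitely generated linear group.

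Killing the vertex and edge groups outside $\Delta$ gives a map $G'\to P*F'$ with $F'$ free. No marked cycle lies in $\Delta$, so the hyperbolic members have loxodromic images. Make $P$ and the elementary closures of these images peripheral. Filling $P$ to a finite group gives a virtually free group, so Lemma \ref{twodim} applies. Now extend $P\to L$ by Theorem \ref{rel}(1), noting that $[L,L]$ has finite index in $L$.
\end{proof}

\subsection{Separating axes}

Call a marked axis $A$ \emph{anchored} if it has an edge $e$ with $G_e$ finitely generated free abelian, such that $\operatorname{Hom}(G_e,\Q)$ is spanned by restrictions of the following classes. They are the virtual classes on $G_w$ that kill $G_{e'}$, where $w$ is an endpoint of an edge of $A$ with stabiliser $G_e$, and $e'$ is an edge of $A$ at $w$.

\begin{lemma}\label{axes}
If all marked axes are anchored, then \textup{(E)} holds for the hyperbolic members.
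\end{lemma}

\begin{proof}
We claim that for some normal finite-index subgroup $G'$, oriented marked axes with the same image in $G'\backslash T$ are $G$-translates. Otherwise, by compactness, an element $\hat g$ of the profinite completion carries an axis $A'$ to an inequivalent axis $A$ in every such quotient. Translating $A'$, we may assume that $\hat g$ lies in the closure of $G_e$.

Let $w$, $e'$ and a class $\alpha$ be as in the definition. By separability, the edge of $A'$ corresponding to $e'$ is $ke'$ for some $k\in G_w$. So $\hat gk$ lies in the closure of $G_{e'}$. Adjusting $\hat g$ and $k$ by elements of $G_e$ and $G_{e'}$, we may assume that both lie in the closure of the domain of $\alpha$. Then $\alpha(\hat g)=-\alpha(k)$ is rational. These classes span, and $\hat\Z/\Z$ is torsion-free, so $\hat g\in G_e$. Hence $\hat gA'=A$, which proves the claim.

No element reverses a marked axis, since members have non-zero height. Now apply Theorem \ref{rel}(1) to the free group $\pi_1(G'\backslash T)$, with the marked cycles as peripheral subgroups.
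\end{proof}

\subsection{Bending}

\begin{proposition}\label{bend}
Suppose that the edge stabilisers are members, and that all finite-index subgroups of $G$ satisfy \textup{(E)}. Suppose that for the following triples $(C,\chi,v)$, some admissible probe on $G$ for $(C,\chi)$ sees $G_v-C$ and kills the hyperbolic members:
\begin{itemize}
\item each edge stabiliser, with $\chi=1$, at both endpoints;
\item each elliptic member, with $\chi=1$, at some vertex that it fixes;
\item each elliptic loose cyclic member, with any weight, at each vertex that it virtually fixes.
\end{itemize}
Then $G$ satisfies \textup{(D)}.
\end{proposition}

\begin{proof}
A \emph{kernel} is a function on pairs of edges of the form $v_e^*(v_{e'})$, where the vectors and covectors lie in an admissible module and are equivariant under a finite-index subgroup. Kernels are closed under sums, products and complex conjugation. Any function of the images of $e$ and $e'$ in a finite quotient $G'\backslash T$ is a kernel.

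\emph{Step 1: two kernels.}
Let $G'\lhd G$ be a finite-index subgroup on which the edge probes and their conjugates are defined. Let $\bar T$ be the universal cover of $G'\backslash T$. A \emph{pinch} is a pair of distinct adjacent edges of $T$ with the same image in $\bar T$. The marked axes project to \emph{marked lines} in $\bar T$. Choose $R$ so that distinct marked lines share fewer than $R$ edges.

Summing the squared moduli of the edge probes gives a kernel $f_0\geqslant0$ that vanishes on the diagonal and is positive on pinches. If $\gamma$ is a sufficiently divisible element of a hyperbolic member, then $f_0(e,\gamma e)=0$. Multiply $f_0$ by the indicator that two edges have the same image in a deep finite cover of $G'\backslash T$. It then vanishes on all pairs lying on a common marked axis.

Products of two cyclic subgroups of a free group are separable. So we may prescribe values on finitely many orbits of pairs in $\bar T$ and along the marked lines, and realise them in a finite cover. We do this twice.

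First, take a kernel $f_1$ with values in $\{0,1\}$. Let it vanish when the images of the edges coincide or lie on a common marked line, and equal $1$ when they are any other pair $R$ steps apart. Put $f=f_0+f_1$. If $f$ vanishes on all pairs of edges of a geodesic in $T$, then that geodesic embeds in $\bar T$, and either has at most $R$ edges or lies on a marked line.

Second, take a kernel $\sigma$ on oriented edges that is odd in each variable. Let it equal $1$ on coherently oriented pairs, possibly equal, that in $\bar T$ are at most $R$ steps apart or lie on a common marked line. Thus:
\begin{equation}\label{gap}
\begin{gathered}
\text{if $f$ vanishes on all pairs in a geodesic $e_j\cdots e_i$,}\\
\text{then $\sigma(e_j,e_i)=1$.}
\end{gathered}
\end{equation}
The modules defining $f$ and $\sigma$ kill the hyperbolic members.

\emph{Step 2: the deformation.}
Write $f(e,e')=v_e^*(v_{e'})$ in a module $W_1$, and $\sigma(e,e')=w_e^*(w_{e'})$ in a module $W_0$, with $w_e$ and $w_e^*$ odd in $e$. Suppose we are also given non-negative functions $x,y$ on edges, arising as coefficients of equivariant families in admissible modules. Adding these modules to $W_1$, we may write $x(e)=\xi(v_e)$ and $y(e)=v_e^*(\eta)$, with $\xi(\eta)=0$. Let $\theta$ be the virtual action on $W_0\oplus W_1$, and put
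\[
N_e=w_e\otimes v_e^*+v_e\otimes w_e^*.
\]
Then $N_e$ is odd in $e$, and $N_e^2=v_e\otimes v_e^*$, and $N_e^3=0$. Fix a vertex $o$ and a number $u$ transcendental over all other entries. If $e_1\cdots e_n$ is the geodesic from $o$ to $go$, define
\[
\theta_u(g)=\exp(uN_{e_1})\cdots\exp(uN_{e_n})\,\theta(g).
\]
This is a virtual representation, and on elliptic subgroups it is conjugate to $\theta$.

Let $A$ be a marked axis, and put $W_A=\bigcap_{e\subset A}\ker v_e^*\leqslant W_1$. For $e\subset A$ we have $v_e\in W_A$. So $N_e$ is strictly triangular for the flag $W_A\subset W_A\oplus W_0\subset W_1\oplus W_0$, which is preserved by the member with axis $A$. That member therefore has the same eigenvalues under $\theta_u$ as under $\theta$. Hence $\theta_u$ is admissible.

Up to positive constants, the terms of $\xi(\theta_u(g)\eta)$ are
\[
u^{2k+2}\,x(e_{j_0})\,\sigma(e_{j_0},e_{i_1})\,f(e_{i_1},e_{j_1})\cdots f(e_{i_k},e_{j_k})\,\sigma(e_{j_k},e_{i_{k+1}})\,y(g^{-1}e_{i_{k+1}}),
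\]
where $j_0\leqslant i_1<j_1\leqslant\dots<j_k\leqslant i_{k+1}$. Among the sequences whose $x$-, $f$- and $y$-factors are all positive, consider those with $k$ maximal. For these, $f$ vanishes on all pairs in each gap from $j_s$ to $i_{s+1}$, since otherwise we could insert another factor. By \eqref{gap}, all their $\sigma$-factors equal $1$. So the leading terms are all positive, and we conclude:
\begin{equation}\label{sees}
\xi(\theta_u(g)\eta)\neq0\quad\text{if $x(e_j)>0$ and $y(g^{-1}e_i)>0$ for some $j\leqslant i$.}
\end{equation}

\emph{Step 3: elliptic members.}
Let $C$ fix $o$. We are given a probe that sees $G_o-C$, so it remains to see $G-G_o$. For the trivial weight, take $x=y=1$.

For a non-trivial weight $\lambda^h$, the member $C$ is isolated. The points that it virtually fixes therefore form a finite subtree $Z$. Shrink $G'$ so that $Z$ embeds in $G'\backslash T$, and take $y=1$. On the $G'$-orbit of an edge $e\subset Z$, let $x(ae)$ be the sum of the squared moduli at $a$ of the given probes for $(C,\lambda^{h/2})$. The stabilisers of edges outside $G'Z$ are not conjugate to $C$ in $G'$. So Lemma \ref{tools}(1) gives a class $\alpha$ that kills them and equals $h$ on $C$. On such edges put $x(ae)=\lambda^{\alpha(a)}$, where $e$ runs over orbit representatives.

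Then $\xi$ has weight $\lambda^h$, and $x$ is positive on every edge leaving $Z$. If $g\in G'$ moves $o$, then $go\notin Z$, and \eqref{sees} applies.

\emph{Step 4: hyperbolic members.}
Let $C$ have axis $A$ through $o$. An element fixing an end of $A$ generates a soluble group together with $C$, and so lies in $C$.

Let $e_1',\dots,e_l'$ be a fundamental domain of $A$ for a finite-index subgroup of $C$ that is killed by the module of $f$. Define $y(e)$ to be $\sum_i f(e,e_i')$, plus a non-negative function on a finite cover that vanishes on the image of $A$ in $\bar T$ and is positive on the edges adjacent to that image. Then $y$ vanishes on $A$, is positive on edges leaving $A$, and comes from a module killing $C$.

For the trivial weight, take $x=y$. The operators $N_e$ with $e\subset A$ annihilate $\xi$ and $\eta$, so $\theta_u$ is a probe for $C$. By \eqref{sees}, it sees the elements with $gA\cap A=\emptyset$. If $g\notin C$ and $gA$ meets $A$, then some edge of $gA$ leaves $A$. These elements are seen by the probe with coefficient $\sum_i y(ge_i')$.

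For a non-trivial weight, take $x(ae)=\lambda^{\alpha(a)}$ on all edges, with $\alpha$ from Lemma \ref{tools}(1). Let $\cdots e_{-2}e_{-1}$ be the ray of $A$ ending at $o$ along which $x$ decays towards infinity. Replace $\xi$ by
\[
\lim_{n\to\infty}\xi\exp(uN_{e_{-n}})\cdots\exp(uN_{e_{-1}}).
\]
This expression is quadratic in $u$. It converges because $v_e^*$ and $w_e^*$ are periodic along $A$, while $x$ decays geometrically. The limit is an eigencovector of weight $\lambda^h$ for $\theta_u|_C$. The expansion in Step 2 now runs over the ray from this end of $A$ to $go$. For $g\notin C$, that ray contains an edge entering $gA$. So the leading coefficient is a non-empty convergent sum of positive terms.
\end{proof}

\section{Two combination theorems}\label{s:comb}

\begin{proposition}\label{tori}
Let $G=F\rtimes\Z$ act cocompactly on a tree with black and white vertices, each edge joining the two colours. Suppose that all stabilisers meet $F$ in finitely generated subgroups, and that:
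\begin{itemize}
\item a white stabiliser is isomorphic to $\Z^2$ and fixes the incident edges;
\item a black stabiliser is a \emph{product} $A\times\langle s\rangle$ with $A\leqslant F$ non-abelian, or is the group of a cusped hyperbolic three-manifold;
\item distinct edges at a black vertex have distinct, maximal abelian stabilisers;
\item distinct product neighbours of a white vertex have independent centres.
\end{itemize}
Then $G$ is flexible.
\end{proposition}

\begin{proof}
Every finite-index subgroup contains one of the same form. By M.~Hall's theorem, subgroups $B\rtimes\langle s\rangle$ with $B\leqslant F$ finitely generated are separable. So the stabilisers are fully separable. The action is acylindrical. After adding white leaves, we may assume that every cusp group is white, and that every member which is not isolated lies in a white stabiliser. Add the white stabilisers to the marking.

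We apply Theorem \ref{rel} to the three-manifold groups and to the free factors $A$ of the products, making the members in them, or their projections, peripheral. The marked axes immerse in $G\backslash T$, so consecutive edges at a black vertex give different peripheral classes.

A \emph{slope} on a white stabiliser is a non-zero homomorphism $\ell$ to $\Q$, up to scaling. At a product vertex $b$, an edge stabiliser has the form $\langle a,s\rangle$ with $a\in A$. The slope killing $s$ is \emph{vertical} for $b$. Every other slope has a coordinate $x_b(\ell)=\ell(a)h(s)/\ell(s)$.

By Theorem \ref{rel}(1) with target $D_\infty$, a vertical slope at a product vertex extends to a class killing the other orbits of edges. The same holds for any slope at a three-manifold vertex. So the marked axes are anchored. An elliptic isolated member is loxodromic in a three-manifold group. There it satisfies (E) by pieces that kill all edges, and these form a balanced mortal system. Thus Lemma \ref{axes} and Proposition \ref{extend} give (E).

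Call a type \emph{pure} if it is $\exp(\ell N)$ for a slope $\ell$ and a nilpotent matrix $N$. We claim that an admissible piece with pure types, all vertical if it is at a product vertex, has positive mass in a balanced mortal system of admissible pieces.

Treat each $N$ separately, and describe masses of types as measures on slopes. At a black vertex $b$, for each orbit of incident edges $e$, we have the following invariant families of pieces.
\begin{enumerate}[(i)]
\item If $b$ is a three-manifold vertex or $\ell$ is vertical, there is a family with measure $\delta_\ell$ on $e$ that kills the other orbits. This is Theorem \ref{rel}(1).
\item Let $b$ be a product vertex, and let $\nu$ be a finitely supported rational measure on non-vertical slopes with $\int x_b\,d\nu=0$. There is a family with measure $\nu$ plus a multiple of $\delta_h$ on $e$, and a multiple of $\delta_h$ on the other orbits.
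\end{enumerate}
For (ii), list the coordinates with multiplicity as $(x_1,\dots,x_k)$. This vector has sum zero, so it lies in the commutator subgroup of $\Q^k\rtimes S_k$. Send $a$ to it and extend virtually to $A$ by Theorem \ref{rel}(1). The coordinates give virtual classes $\beta_i$, and we use the pieces $\exp((h+\beta_i)N)$.

At each white vertex $w$, choose a measure $\nu_w$ that strictly exceeds, on its own support, the contribution of the orbit of the given piece. Give all vertical slopes at all white vertices the same positive mass. For a product neighbour $b$, the function $x_b$ is unbounded in both directions near its vertical slope, where the other coordinates are bounded. So by adding non-vertical slopes we can make each $x_b$ have mean zero off its vertical slope. Finally add mass at $h$, until the $\nu_w$ have a common large total mass. Each black vertex now realises the adjacent measures by means of (i), (ii) and $\exp(hN)$. This is a balanced system.

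It is also mortal. A type entering a three-manifold vertex, or entering a product vertex vertically, is killed by (i). Any other type can be continued with slope $h$ by (ii). At the next product vertex, slope $h$ can be continued with a slope that the following black vertex kills. This proves the claim.

It remains to supply the probes for Proposition \ref{bend}. A cyclic member is detected in a white stabiliser by a pure piece. At a product vertex, Theorem \ref{rel}(2) applied to $A$ detects an edge stabiliser by a piece with vertical types. Both extend, by the claim and Proposition \ref{extend}.

At a three-manifold vertex, apply Theorem \ref{rel}(2), representing each cusp by two unipotent $2\times2$ blocks of slopes $h$ and some $\ell\neq h$. Represent loxodromic members unipotently, adding the weight and its inverse if needed. This detects each member. The types of the resulting piece are sums of such blocks. By inducing pieces of kind (i) for its domain, we can add blocks of slope $h$ at any single cusp class of that domain. Taking multiples, we may thus assume that all types have the form $\exp(hN_0)\oplus(\text{pure})$, with $N_0$ fixed.

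Carry out the construction above for the pure parts, and add the summand $\exp(hN_0)$ to all the auxiliary pieces. Add the piece $\exp(hN_0)$ itself, with masses that make the total mass the same at all vertices. The result is balanced, and its types can be continued to $\exp(hN_0)$. Adding a balanced mortal system containing $\exp(hN_0)$ makes it mortal.
\end{proof}

For cyclic splittings we cannot apply Proposition \ref{bend} directly, since a dilating edge stabiliser is not a member. We will enlarge it to its dilation subgroup, and the next lemma describes the effect on the vertex groups.

Let $H$ be flexible and marked, and let $\{C_x\}$ be a conjugation-invariant set of loose cyclic members. For each conjugacy class, amalgamate $H$ along $C_x$ with a group $\Sigma_x=U_x\rtimes C_x\cong\bs(1,n_x)$, $n_x\geqslant2$. This gives
\[
H^+=\big(\mathop{\ast}_x U_x\big)\rtimes H.
\]
Mark $H^+$ by the members of $H$, with each $C_x$ replaced by the isolated loose member $\Sigma_x$.

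\begin{lemma}\label{star}
The marked group $H^+$ satisfies \textup{(E)} and \textup{(D)}.
\end{lemma}

\begin{proof}
For members of $H$, property (E) follows by composing with the retraction to $H$. A virtual homomorphism from $\Sigma_x$ to a target is virtually unipotent or trivial on $U_x$, so we may take it to be defined on all of $U_x$. Extend its restriction to $C_x$ by (E) in $H$. Then map each $U_y$ equivariantly by the corresponding conjugate, or trivially if $C_y$ is killed.

For (D), identify each $U_x$ with a subgroup of $\Q$. By Lemma \ref{tools}(3), an admissible representation $\theta$ of $H$ has vectors $v_x$ and covectors $v_x^*$ with the following properties. The covectors are virtually equivariant. The vectors are virtually equivariant up to the factors by which conjugation rescales the $U_x$. Moreover, $v_x^*(v_y)=0$ exactly when $x=y$. Letting $r\in U_x$ act by $1+ur\,v_x\otimes v_x^*$, with $u$ transcendental, gives an admissible virtual representation of $H^+$.

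For a member $C$ of $H$ with a given weight, the same lemma lets us enlarge $\theta$ and choose $\xi,\eta$ for $C$ with all $\xi(v_y)$ and $v_y^*(\eta)$ non-zero. For the member $\Sigma_x$, we choose them invariant under $C_x$, with these pairings vanishing exactly when $y=x$. In both cases we put them in separate summands, so that $\xi(\eta)=0$. On a normal form $r_1\cdots r_kg$, with $r_i\in U_{x_i}$ and $g\in H$, the coefficient of $u^k$ is
\[
r_1\cdots r_k\;\xi(v_{x_1})\,v_{x_1}^*(v_{x_2})\cdots v_{x_k}^*(\theta(g)\eta).
\]
So the first probe sees $H^+-H$, and the second sees $H^+-U_xHU_x$. The remaining elements are seen by the probes for $C$ and $C_x$ in $H$, composed with the retraction.
\end{proof}

\begin{proposition}\label{cyclic}
Let $G$ act cocompactly on a tree whose edge stabilisers are infinite cyclic of non-zero height. Suppose that the vertex stabilisers are flexible mapping tori, with heights restricted from $h$, and that all dilation subgroups and all subgroups $\Z^2$ are elliptic. Then $G$ is flexible.
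\end{proposition}

\begin{proof}
The hypotheses pass to finite-index subgroups. Take a normal finite-index subgroup of each vertex group, and kill its intersection with $\ker h$. The result is a graph of two-ended groups on whose edge groups $h$ is injective. It is a central extension of a virtually free group, virtually split by $h$. It follows that the vertex and edge stabilisers, and hence the dilation subgroups, are fully separable.

\emph{Step 1: cylinders.}
The edges whose stabilisers are commensurable with a given edge stabiliser $C$ form a subtree, its \emph{cylinder}, on which the commensurator of $C$ acts cocompactly. A non-trivial element of $\ker h$ fixes at most one vertex. The elements of $\ker h$ that commensurate $C$ are elliptic, so they have a common fixed vertex. Hence cylinders are bounded.

If $C$ is singular or dilating, then it is so in exactly one vertex stabiliser of its cylinder. At all other vertices it has finite index in an isolated cyclic subgroup.

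A marked axis enters and leaves each cylinder that it crosses at different vertices. So it has consecutive edges with non-commensurable stabilisers, one of which is virtually isolated at their common vertex $w$. By separability, they are not conjugate in some finite-index subgroup of $G_w$. Lemma \ref{tools}(1) now shows that the axis is anchored. By Lemma \ref{axes}, (E) holds for the hyperbolic members.

\emph{Step 2: folding.}
Pass to a finite-index subgroup with the following properties. The marked axes immerse in the quotient graph. For consecutive edges of a marked axis, any isolated subgroups of the common vertex stabiliser that contain their stabilisers are equal or are not conjugate there. Every edge stabiliser surjects onto $h(G)$ and acts by a positive integer on any subgroup that it dilates. The last conditions are arranged by intersecting with $h^{-1}(n\Z)$. Edge stabilisers are now constant on cylinders.

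Let $C$ be a dilating edge stabiliser. Its dilation subgroup is $\Sigma=U\rtimes C$, which fixes a vertex $w$. Pull $\Sigma$ outwards from $w$ across the edges of the cylinder, using the identity
\[
G_w*_CG_v=G_w*_\Sigma(\Sigma*_CG_v).
\]
Doing this for all such $C$ gives a splitting with the same underlying graph. Its edge groups are dilation subgroups, isolated cyclic groups or singular cyclic groups, and we add them to the marking. Its vertex groups are of the form $G_v^+$, where the relevant groups $C$ are declared loose in $G_v$. They satisfy (E) and (D) by Lemma \ref{star}. The marked axes still trace the same immersed cycles.

The groups $G_v^+$ are fully separable. Indeed, $G_v^+$ acts cocompactly on the subtree of the old tree spanned by the translates of $v$ and the vertices $w$. For each normal finite-index subgroup $G'$, the quotient of this subtree by $G_v^+\cap G'$ immerses in the quotient of the old tree by $G'$. At $w$ this holds because $C\leqslant\Sigma$. The claim then follows from M.~Hall's theorem and the full separability of $G_v$ and $\Sigma$.

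From now on we use the new tree. In each cylinder, the edge group is isolated at every vertex but at most one. If there is an exception, then the edge group is singular cyclic.

\emph{Step 3: balancing.}
We claim that each admissible piece with target $\SL_n(\CC)$ has positive mass in a balanced mortal system of admissible pieces. We use three kinds of auxiliary pieces, where $N$ is nilpotent:
\begin{enumerate}[(i)]
\item $\exp(hN)$, at any vertex;
\item the piece given by (E) for a type on an isolated edge group;
\item $\exp((h-\alpha)N)$, with $\alpha$ from Lemma \ref{tools}(1) for an isolated edge group.
\end{enumerate}
Call $\exp(hN)$ a \emph{height type}. Every admissible type on a singular cyclic group is of this form. An orbit of pieces (ii) raises the mass of a type on one isolated class and affects no other class. Using (iii) in place of (i) lowers the mass of a height type on one isolated class and affects no other class.

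Start with the orbit of the given piece, all pieces (iii), and the pieces (ii) for all types that occur. Adjust the isolated classes so that masses agree throughout each cylinder, up to multiples of the pieces (i). This is possible because a cylinder has at most one class that cannot be adjusted. Then add pieces (i), with positive masses, to remove the remaining discrepancies.

To check mortality, follow a type along a marked axis to the vertex where it leaves its cylinder. If the edge group is isolated there, a piece (ii) kills the next edge. Otherwise the type is a height type. If the next edge group is isolated at that vertex, a piece (iii) kills it. If not, continue with (i). The axis then leaves the next cylinder at a vertex where its group is isolated. This proves the claim.

An elliptic isolated member satisfies (E) at each vertex that it fixes. The orbits of the resulting pieces, with suitable masses, form a balanced system, and it is mortal as above. So Proposition \ref{extend} completes the proof of (E). By the claim, that proposition also extends the probes of the vertex groups. Now Proposition \ref{bend} gives (D).
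\end{proof}

\section{Characterising linear mapping tori}\label{s:final}

\begin{theorem}\label{flexible}
Every mapping torus containing no $W_{k,l}$ is flexible.
\end{theorem}

We induct on the rank of $F$. Ranks zero and one were covered in Section \ref{s:flex}. We replace $\phi$ by powers without comment.

We will twice apply Proposition \ref{relstep} in the following way. Suppose that $G$ is hyperbolic relative to smaller mapping tori $P_i$. Let $N_i$ be the intersection of $\ker h$ with a deep normal finite-index subgroup of $P_i$, and let $\hat G$ be the resulting filling. By the Dehn filling theorem \cite{GM,Osi}, it is hyperbolic relative to the two-ended groups $P_i/N_i$ and any added cyclic peripheral subgroups. So it is hyperbolic. By Lemma \ref{twodim}, it suffices to show that $\hat G$ is virtually compact special and is virtually a mapping torus.

\begin{proof}[Proof when $\phi$ is surjective]
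Suppose first that the periodic conjugacy classes of $\phi$ are not carried by a proper free factor system. Then $F$ is one-ended relative to finitely many of them, which we may assume are fixed. By Guirardel--Levitt \cite[Sections 3 and 4]{GL}, $\phi$ preserves the canonical relative cyclic JSJ tree. A power of $\phi$ is inner on its rigid vertex groups and acts by mapping classes on its surface vertex groups.

Refine the tree along the Nielsen--Thurston reducing curves. Then $G$ acts on a bipartite tree whose white stabilisers are virtually $\Z^2$. By Thurston's hyperbolisation theorem, its black stabilisers are virtually products or cusped hyperbolic three-manifold groups. Fold together product neighbours of a white vertex whose virtual centres are commensurable. A finite-index subgroup of $G$ now satisfies the hypotheses of Proposition \ref{tori}.

Otherwise, choose a maximal proper periodic free factor system carrying the periodic classes. If it is sporadic, so that $F=B_1*B_2$ or $F=B_1*\Z$, then $\phi$ preserves the corresponding one-edge free splitting. Thus $G$ splits over $\Z$, with smaller mapping tori as vertex groups. Every $\Z^2$ is elliptic, since it normalises a cyclic group generated by a periodic element. Proposition \ref{cyclic} applies.

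If the system is not sporadic, then $\phi$ is fully irreducible and atoroidal relative to it. By a lemma of Guirardel \cite[Section 3]{DKM}, there are no twinned subgroups. So $G$ is hyperbolic relative to the mapping tori of the factors, by Dahmani--Li \cite{DL}. The image of $F$ in $\hat G$ is a free product of finite groups and a free group. Hence $\hat G$ is virtually the mapping torus of a free group automorphism, and it is virtually compact special by \cite{HW15,Agol}.
\end{proof}

\begin{proof}[Proof when $\phi$ is not surjective]
Mutanguha \cite{Mut} represents $\phi$ by an expanding relative immersion. That is, $F$ has a non-trivial free splitting whose tree admits an injective $\phi$-equivariant self-map, sending edges to edge paths, under whose iterates every edge grows without bound. In particular, periodic conjugacy classes are elliptic in this tree.

Collapse all strata but a top one. We obtain an injective equivariant map $f\colon T\to T$ of a non-trivial free splitting. Its transition matrix is $(0)$, or $(1)$, or primitive with leading eigenvalue greater than one. In the first case, $\phi(F)$ is conjugate into a proper free factor, and $G$ is a smaller mapping torus.

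In the second case $f$ is simplicial, and $G$ acts on the direct limit of $T$ under $f$. The edge stabilisers are cyclic of non-zero height, and the vertex stabilisers are smaller mapping tori. A hyperbolic element of $\ker h$ cannot be conjugate to a proper power of itself, nor can it be periodic. So Proposition \ref{cyclic} applies.

Consider the third case. A \emph{$k$-overlap} is an intersection
\[
I=af^k(T)\cap bf^k(T),\qquad a,b\in F,\quad a^{-1}b\notin\phi(F),
\]
that contains an edge. These are relative versions of the pullbacks studied in \cite{Mut}.

\emph{Step 1: long overlaps are axes.}
Let $Df$ send an oriented edge to the first edge of its image. It acts on the finite set of orbits of oriented edges. So there is $k_0$ such that, for $k\geqslant k_0$, two orbits identified by $Df^k$ are already identified by $Df^{k-1}$.

Suppose that $aDf^k(d)=bDf^k(d')$. Then $Df^{k-1}(d')=xDf^{k-1}(d)$ for some $x\in F$. Edge stabilisers are trivial, so $a=b\phi(x)$, which is excluded. Hence each vertex of $I$ is interior to the image of an edge under $af^k$ or under $bf^k$. In particular, $I$ does not branch.

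The trees $af^k(T)$ and $bf^k(T)$ are cocompact under conjugates of $\phi^k(F)$. If $I$ is longer than a constant depending on $k$, then two coherently oriented edges of $I$ are related by both conjugates. They are related by the same element, which preserves $I$. So $I$ is an axis. For each $k$, there are finitely many orbits of such axes.

\emph{Step 2: the periodic case.}
Suppose that some $k$-overlap is an axis for every $k\geqslant k_0$. Each of these is also a $k_0$-overlap. By primitivity, a single axis $A$ then contains a translate of $f^k(e)$ for all $k$ and all edges $e$. So $f(A)$ shares arbitrarily long segments with translates of $A$, and is therefore a translate of $A$.

Every edge lies in a translate of $A$. If two translates share an edge, their images under $f^k$ share a long segment and so coincide. By injectivity, the two translates coincide. Thus the translates of $A$ cover $T$ and meet only in vertices. Replace each of them by the cone on its vertices. This gives another free splitting, on which $f$ induces an injective simplicial map. We conclude as in the second case.

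\emph{Step 3: relative hyperbolicity.}
We may now assume that $k$-overlaps have bounded length for some $k$. We apply the combination theorem of Mj--Reeves \cite{MR} to the ascending HNN-extension. The vertex group $F$ is hyperbolic relative to the vertex stabilisers of $T$, with coned-off space $T$. The edge maps are quasi-isometric embeddings, both before and after coning. They are strictly type-preserving because $f$ is injective.

It remains to check flaring. A geodesic in the Bass--Serre tree ascends and then descends, and lengths in $T$ grow exponentially on ascending. If both parts of a hallway have length at least $k$, then its top segment lies near a $k$-overlap, and so is bounded. A long hallway of large girth is therefore monotone except within $k$ steps of one end, and it flares. The same holds for long hallways bounded by cone points, since their segments have length at least one. Hence $G$ is hyperbolic relative to the mapping tori of the non-trivial periodic vertex groups.

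\emph{Step 4: the fillings.}
Replace each vertex group of $T$ by its finite image in $\hat G$. We obtain a virtually free group acting on a locally finite tree, with an induced endomorphism whose mapping torus is $\hat G$. Passing to a stable image, on which the endomorphism is injective, shows that $\hat G$ is residually finite \cite{BS}. It therefore has a torsion-free finite-index subgroup. This is the fundamental group of the mapping torus of a self-map $f_0$ of a finite graph, induced by $f$.

We claim that $f_0$ is a train track map when the filling is long. The paths $f(e)$ take finitely many orbits of turns, and each orbit of directions is eventually fixed by $Df$. If the two directions of a turn end up in different orbits, the turn never degenerates. Otherwise it becomes $(d,bd)$, for a non-trivial element $b$ of a vertex group. Its later images differ by conjugates of $b$, so they stay non-degenerate provided that $b$ survives in $\hat G$. This proves the claim.

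The transition graph of $f_0$ is a finite cover of that of $f$, so its components are strongly connected. After passing to a power, the graph is thus a union of edge-disjoint connected invariant subgraphs. On each of them, $f_0$ is an expanding irreducible train track map. Their mapping tori meet along orbits of vertices, and so they are vertex spaces in a splitting over infinite cyclic groups. The vertex groups are quasi-convex, hence hyperbolic.

By Dowdall--Kapovich--Leininger \cite{DKL}, each of these train track maps may be replaced by one that is also $\pi_1$-injective, without changing the group. Hagen--Wise \cite{HW16} cubulate the hyperbolic mapping tori of such maps, so the vertex groups are virtually compact special \cite{Agol}. By Wise's quasi-convex hierarchy theorem \cite{WiseB}, so is $\hat G$. Proposition \ref{relstep} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strong}]
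Each $c_i$ is singular or lies in an isolated cyclic subgroup. Mark $G$ by these cyclic subgroups, declaring none of them loose. Now combine Theorem \ref{flexible} with Lemma \ref{tools}(2).
\end{proof}

Our argument produces representations, but no new fibrations. Corollary \ref{noBS} suggests the following extension of Mutanguha's question, which we leave open.

\begin{conjecture}
A mapping torus is virtually free-by-cyclic if and only if it contains no $\bs(1,n)$ with $n\geqslant2$.
\end{conjecture}

\end{document}
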